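\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{claim}[equation]{Claim}

\newcommand{\Gm}{\mathcal{G}^d_{m,l}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}

\title{Polygonal Complexes and Incoherence in Random Groups: subgroups at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the finitely generated subgroups of a random group in Gromov's density model.
For every number of generators $m \geq 2$ and every density $0<d<1/2$ we prove that a random group is incoherent and has undecidable subgroup membership problem.
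This is deduced from an embedding theorem: a random group contains, quasi-convexly, a finite index subgroup of the fundamental group of any fixed directed $k$-gonal complex with $k>10/d$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

A basic measure of the complexity of a group is the behaviour of its finitely generated subgroups.
The group is \emph{coherent} if all of them are finitely presented, and it has \emph{decidable membership problem} if for each of them some algorithm recognises the words representing its elements.
Free groups and surface groups have both properties, while Rips \cite{Rips} constructed hyperbolic groups with neither.
It is natural to ask on which side a generic hyperbolic group falls.
We take generic to mean a group in the Gromov density model $\Gm$ with $0<d<1/2$ \cite{Gromov,Ollivier}.

Such a group has an aspherical presentation of positive Euler characteristic, and so has positive second $L^2$-Betti number.
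Conjectures and questions of Gromov and Wise, collected in \cite[Conj.~1.1]{FLS}, therefore predict that it is incoherent.
Kielak, Kropholler and Wilkes proved this for $m=2$ and $d<1/6$ \cite[Prop.~2.12 and the following remark]{KKW}.
Recently Fisher, Linton and S\'anchez-Peralta \cite{FLS} showed that a two-dimensional virtually RFRS group with positive second $L^2$-Betti number is incoherent.
This confirms Wise's conjecture on incoherence in the few-relator model, and by \cite{OW,Agol} it covers all $m \geq 2$ at densities $d<1/6$.

These proofs use homomorphisms from finite index subgroups onto $\mathbb{Z}$.
At high density there are none, since random groups have property (T) for $d>1/3$ \cite{Zuk,KK} and indeed, by a new theorem of Oppenheim \cite{Oppenheim}, for $d>1/4$.
For background we refer to \cite{Wise-survey} on coherence and to \cite{Ollivier} on random groups.

Our main theorem answers both questions at all densities.

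\begin{theorem}(Incoherence and undecidability)\label{t:headline}
Let $m\geq 2$ and $0<d<1/2$.
With overwhelming probability $G\sim\Gm$ has a finitely generated subgroup $N$ such that every finitely generated recursively presented group is isomorphic to $P/N$ for some finitely generated subgroup $P \leq G$ with $N \trianglelefteq P$.
In particular, with overwhelming probability,
\begin{itemize}
\item[(1)] $G$ is incoherent,
\item[(2)] membership in $N$ is undecidable,
\item[(3)] $G$ is not subgroup separable, and has two finitely generated subgroups whose intersection is not finitely generated.
\end{itemize}
\end{theorem}

As far as we know, (1) is new for $1/6\leq d<1/2$ and (2) is new at every density.
The theorem follows from a Rips construction and an embedding theorem for the following class of complexes.

\begin{definition}(Directed polygonal complex)\label{d:directed}
A \emph{directed $k$-gonal complex} is a finite connected $2$-complex $Y$ with oriented edges and at least one face such that
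\begin{itemize}
\item[(1)] each face is attached along a directed closed path of length $k$,
\item[(2)] each edge lies in a face,
\item[(3)] no path of length two occurs at two different corners of faces.
\end{itemize}
\end{definition}

There is no bound on the number of faces around an edge, so the Euler characteristic can be large and positive.

\begin{theorem}(Virtual embedding)\label{t:main}
Let $m\geq 2$, $0<d<1/2$ and $k>10/d$, and let $Y$ be a directed $k$-gonal complex.
With overwhelming probability $G\sim\Gm$ has a quasi-convex subgroup isomorphic to a finite index subgroup of $\pi_1 Y$.
\end{theorem}

The closest earlier results are those of Calegari and Walker \cite{CWalker}, who found quasi-convex surface subgroups in random groups, and of Calegari and Wilton \cite{CWilton}, who found fundamental groups of hyperbolic $3$-manifolds with totally geodesic boundary.
All of those subgroups are coherent and have negative Euler characteristic.
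In \cite{CWilton} the commensurability class of the $3$-manifold is allowed to vary in an infinite family, and the authors doubt that a fixed class can be obtained.
In the density model it can.

\begin{corollary}(Fixed commensurability classes)\label{c:fixed}
Let $m\geq 2$ and $0<d<1/2$, and fix one of the following groups $\Gamma$:
\begin{itemize}
\item[(1)] Bourdon's building lattice $\langle g_i,\ i\in\mathbb{Z}/k \mid g_i^q,\ [g_i,g_{i+1}]\rangle$, where $k>10/d$ and $q\geq 2$ is arbitrary,
\item[(2)] the reflection group of the regular hyperideal octahedron in $\mathbb{H}^3$ with dihedral angles $\pi/n$, where $n>5/d$.
\end{itemize}
With overwhelming probability a torsion-free finite index subgroup of $\Gamma$ embeds quasi-convexly in $G\sim\Gm$.
In case (2) it is the fundamental group of a compact hyperbolic $3$-manifold with totally geodesic boundary.
\end{corollary}

\begin{remark}
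The index in Theorem \ref{t:main} depends on $G$, and the constant $10$ has not been optimised.
Unlike \cite{CWalker,CWilton} we need $d>0$, and prove nothing about the few-relator model.
\end{remark}

Our starting point is Frost's work on conformal dimension \cite{Frost}, which develops a method of \cite{CWalker}.
Frost builds a branching complex, a round tree, from a small part of the relators, using the fact that at positive density any short word can be completed to a relator.
He then shows that the remaining relators, being independent of the complex, do not shorten its geodesics: a shortcut would give a diagram with at least half of its boundary prescribed.
Theorem \ref{t:shortcuts} is our version of this principle.

A round tree is built outwards and never has to close up, whereas a subgroup requires a periodic labelling of $\widetilde Y$.
We obtain one in three steps.
First we find a cover $Z$ of $Y$ on which a free group acts cocompactly, and in which every finite set of faces is only loosely glued together.
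Next we label the edges of $Z$ at random and condition every face to read a relator and every short geodesic to remain long in $G$.
Frost's principle says that each single geodesic is unlikely to fail, and a cluster expansion takes the place of his union bound over all geodesics.
The outcome is an invariant measure on good labellings.
Finally, a theorem of Bowen \cite{Bowen}, who used it to map finite index subgroups of free groups into lattices, converts the invariant measure into a periodic labelling.

\subsection*{Organisation}

Section \ref{s:prelim} collects background on random groups, small cancellation and subshifts.
In Section \ref{s:complexes} we give examples of directed complexes, among them the Rips construction, and build the cover $Z$.
Section \ref{s:lengths} rules out shortcuts for a single path, and Section \ref{s:cluster} contains the cluster expansion.
In Section \ref{s:build} we combine these to prove Theorem \ref{t:main}, and then deduce Theorem \ref{t:headline} and Corollary \ref{c:fixed}.

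\section{Preliminaries}\label{s:prelim}

This section fixes notation and records the known results that we use.

\subsection{Random Groups}

Let $S$ be a set of $m \geq 2$ generators and put $b=2m-1$.
The number $N_l$ of cyclically reduced words of length $l$ satisfies $b^l\leq N_l\leq 2b^l$ \cite[Thm.~1.1]{Rivin}.
For a word $w$ and a list $P$ of relators, $|w|$ is the length of $w$ and $|w|_P$ is the word length of its image in $\langle S\mid P\rangle$.

\begin{definition}(Density model)
A group $G\sim\Gm$ is given by $\langle S\mid R\rangle$, where $R=(r_1,\dots,r_M)$ is a list of $M=\lfloor b^{dl}\rfloor$ independent uniformly random cyclically reduced words of length $l$.
An event holds \emph{with overwhelming probability} if its probability tends to $1$ as $l\to\infty$, all other data being fixed.
\end{definition}

Call $R$ \emph{isoperimetric} if every word $w$ that is trivial in $\langle S\mid R\rangle$ bounds a van Kampen diagram with at most $|w|/((1/2-d)l)$ faces.

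\begin{theorem}(Gromov--Ollivier, \cite[Sec.~I.3]{Ollivier})\label{t:GO}
For $0<d<1/2$, with overwhelming probability $R$ is isoperimetric and the Cayley graph of $G$ is $4l/(1-2d)$-hyperbolic.
\end{theorem}

We use the local-to-global property of quasi-geodesics in the following form.

\begin{theorem}(Local to global, \cite[Ch.~3, Thm.~1.4]{CDP})\label{t:local}
For each $\delta\geq0$ there are integers $T,\lambda\geq1$ with the following property.
If points $p_0,\dots,p_n$ of a $\delta$-hyperbolic geodesic space satisfy
$$|i-j|/3\leq \operatorname{dist}(p_i,p_j)\leq 2|i-j| \quad\text{whenever } |i-j|\leq T,$$
then $\operatorname{dist}(p_0,p_n)\geq n/\lambda-\lambda$.
\end{theorem}

\subsection{Diagrams Under Small Cancellation}

The next lemma is a standard consequence of the classification of small cancellation diagrams.

\begin{lemma}(Words with short overlaps)\label{l:ladder}
Let $P$ be a finite list of cyclically reduced words of length $l$.
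Suppose that no word longer than $l/20$ occurs at two different places in the cyclic words $r^{\pm1}$, $r\in P$.
If a reduced word $w$ has no subword longer than $3l/5$ in common with these cyclic words, then $|w|_P\geq|w|/2$.

\begin{proof}
Let $\alpha$ be a geodesic word representing the same element as $w$, and let $D$ be a diagram of least area for $w\alpha^{-1}$.
The two points of the boundary cycle where $w$ and $\alpha$ meet are its \emph{ends}.
Interior arcs of $D$ have length at most $l/20$.
A \emph{shell} is a face whose boundary consists of one subpath of the boundary cycle, its outer path, and at most three interior arcs.
A \emph{spur} is an edge with a vertex of degree one.
By \cite[Thm.~9.4]{MW}, either $D$ is a point or a single face, or it is a ladder whose first and last cells are shells or spurs, or it has at least three shells or spurs.

The outer path of a shell has length at least $17l/20$, so it is a subpath of neither $w$ nor $\alpha$, and has an end in its interior.
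The tip of a spur is an end because $w$ and $\alpha$ are reduced.
This excludes the last case, and shows that a ladder runs from one end to the other.
So each edge lying in no face is traversed once by $w$ and once by $\alpha$, and the boundary of each face consists of a subpath of $w$, a subpath of $\alpha$ and at most two interior arcs.
Each face contributes at most $3l/5$ to $|w|$ and at least $l-3l/5-2l/20=3l/10$ to $|\alpha|$.
\end{proof}
\end{lemma}

\subsection{Subshifts over Free Groups}

Let $F$ be a finitely generated free group and $\mathcal A$ a finite set, and let $F$ act on $\mathcal A^F$ by left translation.
Given a ball $B$ about $1$ in $F$, the \emph{pattern} of $y\in\mathcal A^F$ at $g$ is the function $h\mapsto y(gh)$ on $B$.
A \emph{subshift of finite type} is the set of all $y$ whose patterns belong to a given subset of $\mathcal A^B$.
We include the short proof of Bowen's theorem for the reader's convenience.

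\begin{theorem}(Periodic points, \cite[Thm.~2.1]{Bowen})\label{t:bowen}
If a subshift of finite type over $F$ carries an invariant Borel probability measure, then it has a point fixed by a finite index subgroup of $F$.

\begin{proof}
Let $n_p$ be the probability of the pattern $p$ at $1$.
For a free generator $s$ let $n^s_{pp'}$ be the probability of $p$ at $1$ and $p'$ at $s$.
Invariance gives $\sum_{p'}n^s_{pp'}=n_p$ and $\sum_p n^s_{pp'}=n_{p'}$.
These homogeneous equations have integer coefficients, so we may replace the numbers by a non-negative integer solution with the same support.

Take a finite set $\Omega$ with $n_p$ points of colour $p$, and write $p_\omega$ for the colour of $\omega$.
Let $s$ act on the right by a permutation sending exactly $n^s_{pp'}$ points of colour $p$ to points of colour $p'$.
For a generator or inverse generator $s$ we then have $p_{\omega s}(h)=p_\omega(sh)$ whenever $h,sh\in B$.
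Induction on the length of $h\in B$ gives $p_\omega(h)=p_{\omega h}(1)$.
Fix $\omega$ and put $y(g)=p_{\omega g}(1)$.
The pattern of $y$ at $g$ is $p_{\omega g}$, which is allowed, and $y$ is fixed by the stabiliser of $\omega$.
\end{proof}
\end{theorem}

\section{Directed Polygonal Complexes}\label{s:complexes}

This section involves no probability.
We first show that the class of directed complexes is rich, and then construct the cover that we will label.

\subsection{Geometry and Examples}\label{ss:examples}

Let $Y$ be a directed $k$-gonal complex with $k\geq 6$.
Each corner joins an incoming edge to an outgoing edge, so the links of $Y$ are simple bipartite graphs and have girth at least $4$.
Make each face a regular right-angled hyperbolic $k$-gon.
The universal cover $\widetilde Y$ is then CAT$(-1)$ \cite[Ch.~II.5]{BH}, and $\pi_1Y$ is hyperbolic and torsion-free.
Joining the centre of each face to the midpoints of its sides turns $Y$ into a non-positively curved square complex.
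Hence $\pi_1Y$ is virtually special \cite{Agol}, and its quasi-convex subgroups are separable \cite{HW}.

The following is a variant of the construction of Rips \cite{Rips}.
The use of words without repeated two-letter subwords comes from Wise \cite{Wise-incoherent}.

\begin{lemma}(Directed Rips construction)\label{l:rips}
For every finitely presented group $Q$ and every $k\geq8$ there is a directed $k$-gonal complex $Y$ and a surjection $\pi_1Y\to Q$ with finitely generated kernel.

\begin{proof}
Triangulating a presentation and adding formal inverses, we may present $Q$ on a finite set $X$ with a fixed-point-free involution $x\mapsto\bar x$, with relators $x\bar x$ for $x\in X$ and finitely many relators $xyz$ with $x,y,z\in X$.
Let $\mathsf A$ be a set of $n$ further generators, where $n$ is large.
Form the following cyclic words of length $k$, in which $*$ denotes a blank:
\begin{itemize}
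\item[(i)] $c\,x\,\bar x\,c'*\dots*$ for each $x\in X$,
\item[(ii)] $c\,x\,a\,\bar x\,c'*\dots*$ for each $x\in X$ and $a\in\mathsf A$,
\item[(iii)] $c\,x\,c'\,y\,c''\,z\,c'''*\dots*$ for each relator $xyz$,
\item[(iv)] $c*\dots*$ for each auxiliary generator $c$.
\end{itemize}
Here every occurrence of $c,c',c'',c'''$ in (i)--(iii) stands for a different new \emph{auxiliary} generator.
The two-letter subwords without blanks are pairwise distinct.
The total length of the words is at most $Cn$, with $C$ independent of $n$.

Fill the blanks one at a time with letters of $\mathsf A$, never using a letter that already occurs $n/10$ times or more.
This rule forbids at most $10C$ letters.
For large $n$ it ensures that no letter outside $X$ ever occurs more than $n/10+1$ times.
The neighbours of a blank are not in $X$, so at most $2(n/10+1)+1$ choices would create a repeated two-letter subword.
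For large $n$ we can therefore fill all the blanks without a repetition.
The presentation complex $Y$ of the resulting words is a directed $k$-gonal complex.

Let $N=\langle\mathsf A\rangle\leq\pi_1Y$.
By (iv) it contains the auxiliary generators, so by (i) and (ii) it contains $x\bar x$ and $xa\bar x$, and hence $xax^{-1}$.
Thus $xNx^{-1}\subset N$ for all $x\in X$.
As $x^{-1}\in\bar xN$, also $x^{-1}Nx=\bar xN\bar x^{-1}\subset N$.
So $N$ is normal, and killing it leaves the given presentation of $Q$.
\end{proof}
\end{lemma}

\begin{lemma}(Buildings and octahedra)\label{l:examples}
Each group $\Gamma$ in Corollary \ref{c:fixed} has a finite index subgroup which is the fundamental group of a directed $k$-gonal complex, where $k=2n$ in case (2).

\begin{proof}
(1) The faces of Bourdon's building \cite{Bourdon} are the elements of $\Gamma$, its edges are the cosets of the groups $\langle g_i\rangle$, and its vertices are the cosets of the groups $\langle g_i,g_{i+1}\rangle$.
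It is simply connected and its links are complete bipartite graphs.
Orient $g\langle g_i\rangle$ from $g\langle g_{i-1},g_i\rangle$ to $g\langle g_i,g_{i+1}\rangle$.
The kernel of $\Gamma\to(\mathbb Z/q)^k$ acts freely, and the quotient is as required.

(2) Here $\Gamma$ is the Coxeter group with a generator for each vertex of a cube and a relation $(st)^n=1$ for each edge.
Its Davis complex is a simply connected complex of $2n$-gons whose links are the graph of the cube.
Let $S_0\sqcup S_1$ be the bipartition of this graph.
Orient the edge $\{g,gs\}$ away from its endpoint of even length if $s\in S_0$, and towards it if $s\in S_1$.
Every face is then directed.
Take the quotient by a torsion-free finite index subgroup consisting of elements of even length.
\end{proof}
\end{lemma}

\subsection{Sparse Covers}

If every edge of a finite $k$-gonal complex lies in $q$ faces, there are only $k/q$ edges for each face, and asking all faces to read relators is a heavily overdetermined problem.
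The next theorem gives a cover in which no finite part of the problem is like this, and on which a free group still acts cocompactly.

\begin{theorem}(Sparse covers)\label{t:sparse}
Let $Y$ be a directed $k$-gonal complex, $k\geq6$.
There is a covering $Z\to Y$, possibly disconnected, and a free cocompact action of a finitely generated free group $F$ on $Z$ by deck transformations, such that
\begin{itemize}
\item[(1)] the edges of $Z$ have $F$-invariant \emph{types} in $\{1,\dots,k\}$, and the sides of each face have types $1,\dots,k$ in order,
\item[(2)] for every $n$, any $n$ distinct faces of $Z$ contain at least $(k-5)n$ distinct edges.
\end{itemize}

\begin{proof}
The cochain with value $1$ on every oriented edge is a cocycle modulo $k$.
After passing to a component of the associated cover, the vertices of $Y$ have heights in $\mathbb Z/k$ which increase by one along each edge.
Give type $i$ to the edges from height $i-1$ to height $i$.
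Then (1) holds in every further cover.

\emph{Tracks.}
Put $h=\lfloor k/2\rfloor-1$.
For $2\leq i\leq h$ say that the edges of types $i$ and $k+1-i$ have \emph{level} $i$.
The other edges have no level.
The two sides of level $i$ of a face are separated by at least two sides in either direction.
As the face is right-angled, the shortest segment between them meets both orthogonally at interior points, whose positions depend only on the types.
A component of the union of these segments, for fixed $i$, is an \emph{$i$-track}.
Each face meets exactly one $i$-track.

Two segments with a common endpoint make an angle $\pi$ there.
So an $i$-track in $\widetilde Y$ is a convex tree.
Its stabiliser acts cocompactly on it, and is therefore quasi-convex and separable.

Let $f\neq f'$ be faces of $\widetilde Y$ with a common edge $e$ which is not of level $i$.
We claim that their $i$-tracks $\tau,\tau'$ differ.
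Gluing $f$ to $f'$ along $e$ gives a convex hyperbolic polygon.
Since links have girth at least $4$, it maps to $\widetilde Y$ by a local isometry, and so has convex image.
If $\tau=\tau'$, then $\tau$ contains a geodesic from $f$ to $f'$, and this geodesic meets $e$.
But $\tau$ meets the $1$-skeleton only in the interiors of edges of level $i$, which proves the claim.

If $\tau'=g\tau$ for some $g\in\pi_1Y$, separability gives a finite index normal subgroup $K$ with $g\notin K\operatorname{Stab}(\tau)$, and then no element of $K$ takes $\tau$ to $\tau'$.
Intersect these subgroups over the finitely many orbits of triples $(f,f',i)$.
We obtain a finite cover $\widehat Y$ with the following property:
\begin{itemize}
\item[$(*)$] distinct faces with a common edge which is not of level $i$ meet different $i$-tracks.
\end{itemize}

\emph{The cover.}
Let $F$ be the free group on the set of all tracks of $\widehat Y$.
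For an edge $e$ of level $i$ meeting the track $\tau$, put $c(e)=\tau$ if $e$ has type $i$ and $c(e)=\tau^{-1}$ if it has type $k+1-i$.
Put $c(e)=1$ for all other edges.
Around a face with tracks $\tau_2,\dots,\tau_h$ the product of these values is $\tau_2\cdots\tau_h\tau_h^{-1}\cdots\tau_2^{-1}=1$.
So there is a covering $Z\to\widehat Y$ with vertex set $F\times\widehat Y^{(0)}$, in which an edge $e$ from $v$ to $v'$ lifts to edges from $(g,v)$ to $(gc(e),v')$.
The group $F$ acts freely on the left with quotient $\widehat Y$.

Let $\pi$ be the map from $Z^{(1)}$ to the Cayley tree of $F$ given by $(g,v)\mapsto g$.
The boundary of a face $f$ maps onto a geodesic segment $I_f$ labelled $\tau_2\cdots\tau_h$.
Each edge of $I_f$ is the image of two sides of $f$.
Two further sides collapse to the first vertex of $I_f$, and $k-2h\leq3$ collapse to the last.
Hence any vertex of $I_f$ lies in $\pi(e)$ for at most five sides $e$ of $f$.

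If distinct faces $f,f'$ of $Z$ share an edge $e$, then their images in $\widehat Y$ are distinct, and $(*)$ gives $I_f\cap I_{f'}=\pi(e)$.
Let $p(f)$ be the vertex of $I_f$ nearest to $1$.
Both $p(f)$ and $p(f')$ lie on the geodesic from $1$ to any point of $I_f\cap I_{f'}$, and the later of the two belongs to this intersection.
So $p(f)\in\pi(e)$ for all but at most one of the faces $f$ containing $e$.

Now take $n$ faces, and for each of their edges $e$ let $t_e\geq1$ be the number of them that contain $e$.
Then
\begin{equation}\label{eq:sparse}
\sum_e(t_e-1)\leq\#\{(f,e): e\subset\partial f,\ p(f)\in\pi(e)\}\leq5n .
\end{equation}
As $\sum_et_e=kn$, this proves (2).
\end{proof}
\end{theorem}

\begin{corollary}(Loose faces)\label{c:loose}
In any finite set $\cF$ of faces of $Z$, at least $|\cF|/11$ faces share at most $10$ of their sides with other faces of $\cF$.

\begin{proof}
By \eqref{eq:sparse} the total number of shared sides is $\sum_{t_e\geq2}t_e\leq10|\cF|$.
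So at most $10|\cF|/11$ faces have $11$ or more.
\end{proof}
\end{corollary}

\section{Probabilistic Control of Lengths}\label{s:lengths}

In this section we estimate the length of one word in two stages.
We show that independent random relators are unlikely to shorten it, and then that it is long modulo the few relators on which it depends.

\subsection{Ruling Out Shortcuts}

The next theorem adapts \cite[Thm.~4.6, Lem.~5.3]{Frost}.
As in that paper, repeated relators are handled by Ollivier's method \cite[Sec.~V.b]{Ollivier}.

\begin{theorem}(Lengths survive the quotient)\label{t:shortcuts}
Fix $m\geq2$, $0<d<1/2$ and $C\geq1$.
There is a polynomial $Q$ with the following property.
Let $P$ be any list of at most $C$ cyclically reduced words of length $l$, and $w$ any word of length at most $Cl$.
Form $R$ by adding to $P$ at most $b^{dl}$ independent uniformly random cyclically reduced words of length $l$.
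Then
$$\mathbb P\big(R\text{ is isoperimetric and }|w|_R<|w|_P\big)\leq Q(l)\,b^{(d-1/2)l}.$$

\begin{proof}
We may assume that $w$ is reduced.
Suppose that the event occurs.
Let $\alpha$ be a geodesic word for $w$ in $\langle S\mid R\rangle$, and let $D$ be a diagram of least area for $w\alpha^{-1}$.
It has at most $2C/(1/2-d)$ faces.
Each face bears a member of the list $R$, read from some starting point in some direction.
Call the face \emph{old} if this member is in $P$ and \emph{new} otherwise.
The number $\nu$ of new faces is positive, since $|\alpha|<|w|_P$.

The \emph{shape} of $D$ consists of the unlabelled planar complex, the division of its boundary into the paths $w$ and $\alpha$, the starting point and direction of each face, the member of $P$ on each old face, and the partition of the new faces into classes bearing the same member of $R$.
Only the two endpoints of $w$ can have degree one.
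So $D^{(1)}$ has $O(l)$ edges and is a subdivision of one of boundedly many plane graphs.
The number of shapes is therefore bounded by a polynomial in $l$, and it suffices to show that each occurs with probability at most $2b^{(d-1/2)l}$.

Let $I$ be the set of edges with a new face on both sides, and $z$ the set of edges with a new face on exactly one side.
Then $l\nu=2|I|+|z|$.
Call an edge of $z$ \emph{restricted} if it does not lie on $\alpha$.
Such an edge lies on $w$ or on an old face, so its label is determined by the shape.

\begin{claim}\label{cl:half}
At least half of the edges of $z$ are restricted.
\begin{proof}
Modulo $2$, the set $z$ is the boundary of the sum of the new faces, so it is a cycle.
Measure distances in $D^{(1)}$ from the initial vertex of $\alpha$.
For each $j$, an even number of the edges of $z$ join distance $j$ to distance $j+1$.
The path $\alpha$ is geodesic in $D^{(1)}$, because it maps to a geodesic of the Cayley graph.
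So each of its edges is of this kind, with a different $j$ for each edge.
Every edge of $z$ on $\alpha$ can thus be matched with a restricted edge having the same $j$.
\end{proof}
\end{claim}

Number the classes of new faces so that their sizes satisfy $m_1\geq\dots\geq m_n$, and put $m_{n+1}=0$.
A \emph{position} is a pair $(j,t)$, denoting the $t$-th letter of the relator of class $j$.
Order positions lexicographically.
The two sides of an edge of $I$ have different positions, since otherwise two faces would cancel, contradicting minimality.
Call a position \emph{forced} if it occurs on a restricted edge, or is the larger of the two positions on an edge of $I$.
The letter in a forced position is determined by the shape and by the letters in earlier positions.

Let $\kappa_j$ be the number of forced positions of class $j$.
By Claim \ref{cl:half},
$$\sum_jm_j\kappa_j\geq|I|+|z|/2=\frac l2\sum_jm_j .$$
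Summation by parts gives $\sum_{i=1}^n(m_i-m_{i+1})\sum_{j\leq i}(\kappa_j-l/2)\geq0$.
Hence $\kappa_1+\dots+\kappa_i\geq il/2$ for some $i\geq1$.
Given the relators of the earlier classes, at most $2b^{l-\kappa_j}$ reduced words are possible for class $j$.
There are at most $b^{idl}$ ways to assign distinct random members of $R$ to the first $i$ classes.
So the shape occurs with probability at most
$$b^{idl}\prod_{j\leq i}2b^{-\kappa_j}\leq\big(2b^{(d-1/2)l}\big)^i .$$
Since a probability is at most $1$, this implies the required bound.
\end{proof}
\end{theorem}

\subsection{Random Labellings}\label{ss:labellings}

From now on fix $m,d,k,Y$ as in Theorem \ref{t:main}, so that $k\geq21$, and fix $Z$ and $F$ from Theorem \ref{t:sparse}.
We always assume $l$ to be large.

Put $L=l/k$ and choose integers $l_1+\dots+l_k=l$ with $|l_i-L|<1$.
Fix $a\in S$, and let $A_i$ be the set of reduced words of length $l_i$ that begin and end with $a$.
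Then $b^{l_i-3}\leq|A_i|\leq b^{l_i}$.
Concatenation identifies $A=A_1\times\dots\times A_k$ with a set of cyclically reduced words of length $l$.

\begin{definition}(Labellings and straight paths)
A \emph{labelling} $x$ assigns to each edge $e$ of $Z$ a word $x_e\in A_i$, where $i$ is the type of $e$.
The reversed edge has label $x_e^{-1}$.
We write $x_f\in A$ for the label of a face $f$ and $x(\gamma)$ for the label of an edge path $\gamma$.
The measure $\mu$ chooses the $x_e$ independently and uniformly.
An edge path in $Z$ is \emph{straight} if it lifts to a geodesic of the graph $\widetilde Y^{(1)}$.
\end{definition}

\begin{lemma}(Straight paths modulo few relators)\label{l:few}
Fix a finite set $\cE$ of faces of $Z$ and a straight path $\gamma=e_1\cdots e_t$, and put $P=(x_f)_{f\in\cE}$.
With $\mu$-probability tending to $1$ we have $|x(\gamma)|_P\geq tL/3$.

\begin{proof}
Let $s=\lceil\sqrt l\,\rceil$, and consider the words $x_e^{\pm1}$, where $e$ ranges over the finitely many edges of $\gamma$ and $\cE$.
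There are $O(l^2)$ pairs of distinct places for a subword of length $s$ in these words.
A subword of a reduced word cannot overlap an occurrence of its inverse.
In all other cases, equality of the two subwords determines $s$ letters in terms of earlier ones, and so has probability $O(b^{-s})$.
We may therefore assume:
\begin{itemize}
\item[$(**)$] no word of length $s$ occurs at two different places in the words $x_e^{\pm1}$.
\end{itemize}
As $\gamma$ does not backtrack, the reduced form of $x(\gamma)$ is then $w=y_1\cdots y_t$, where the \emph{block} $y_j$ is the label of $e_j$ with fewer than $s$ letters removed from each end.

Suppose that a subword $v$ of $w$ also occurs in a cyclic word $x_f^{\pm1}$, $f\in\cE$.
Let $n$ be the number of blocks that meet $v$ in at least $2s$ letters.
These blocks are consecutive, and $|v|\leq n(L+1)+4s$.
If $y_j$ is one of them, then some $s$ consecutive letters of $y_j\cap v$ lie within the label of a single side of $f$.
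By $(**)$ this side is $e_j$, traversed in the same direction, and $y_j\cap v$ occupies its original place in the label.
Consecutive blocks are adjacent in $v$, so they give consecutive sides.
Thus $\gamma$ follows $\partial f$ for $n$ edges.
As $\gamma$ is straight, $n\leq k/2$, and so $|v|\leq3l/5$.

The same argument applies to a word $v$ occurring at two different places in the cyclic words $x_f^{\pm1}$, with the labels of the sides as blocks.
If $n\geq2$, the two occurrences follow a common path of length two, and by Definition \ref{d:directed}(3) they are at the same place.
Hence $|v|\leq L+1+4s\leq l/20$, using $k\geq21$.

Lemma \ref{l:ladder} now gives $|w|_P\geq t(L-1-2s)/2\geq tL/3$.
\end{proof}
\end{lemma}

\section{Conditioning on Infinitely Many Constraints}\label{s:cluster}

We will need to reweight $\mu$ at every face of $Z$ at once, in an $F$-invariant way.
Since $F$ is not amenable, invariance cannot be obtained by averaging.
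We show instead that the finite reweightings have a unique limit.
The argument is a cluster expansion of the kind used in statistical mechanics \cite{KP,Dobrushin}; see \cite{SS} for its relation to the Lov\'asz local lemma.

Let $V$ be a countable graph.
For $C\subset V$ let $N[C]$ be the set of vertices at distance at most $1$ from $C$, and suppose that $|N[v]|\leq\Delta$ for all $v$.
Let $\mu$ be a product probability measure on a countable product of finite sets.
Suppose that the coordinates are covered by finite sets $U_v$, $v\in V$, with $U_v\cap U_{v'}=\emptyset$ unless $v'\in N[v]$.
A function is \emph{supported on} $W\subset V$ if it depends only on the coordinates in $\bigcup_{v\in W}U_v$, and is \emph{local} if it is supported on a finite set.
Fix $0<\theta=\theta(\Delta)<1$ so small that
\begin{equation}\label{eq:theta}
\sum_{s\geq1}2\Delta s\,(2^{\Delta+1}\Delta^2\theta)^s\leq1/2 .
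\end{equation}

\begin{lemma}(Uniqueness of the limit)\label{l:cluster}
For each $v\in V$ let $u_v\geq-1$ be a function supported on $\{v\}$.
Suppose that for every local function $g$ there is a constant $K_g$, with $K_1=1$, such that
\begin{equation}\label{eq:hyp}
\Big|\int g\prod_{v\in C}u_v\,d\mu\Big|\leq K_g\,\theta^{|C|}\quad\text{for all finite }C\subset V.
\end{equation}
Then $\Xi(\Lambda)=\int\prod_{v\in\Lambda}(1+u_v)\,d\mu$ is positive for every finite $\Lambda\subset V$.
Moreover, the probability measures
$$\mu_\Lambda=\Xi(\Lambda)^{-1}\prod_{v\in\Lambda}(1+u_v)\,\mu$$
converge weakly along every exhaustion of $V$ by finite sets, and the limit does not depend on the exhaustion.

\begin{proof}
Write $\omega(C)=\int\prod_{v\in C}u_v\,d\mu$.
A given vertex lies in at most $\Delta^{2s}$ connected sets of size $s$, as one sees by walking around a spanning tree.

\emph{Positivity.}
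Put $\xi(\Lambda,v)=\Xi(\Lambda)/\Xi(\Lambda\setminus\{v\})$, which is $1$ if $v\notin\Lambda$.
We show by induction on $|\Lambda|$ that $\Xi(\Lambda)>0$ and $|\xi(\Lambda,v)-1|\leq1/2$.
Let $v\in\Lambda$.
Expand $\Xi(\Lambda)$ as a sum over subsets of $\Lambda$, and group the subsets containing $v$ by their component $C$ through $v$.
By independence,
$$\Xi(\Lambda)=\Xi(\Lambda\setminus\{v\})+\sum_C\omega(C)\,\Xi(\Lambda\setminus N[C]),$$
where $C$ ranges over the connected sets with $v\in C\subset\Lambda$.
For each $C$ fix an enumeration $v_1,\dots,v_p$ of $N[C]\setminus\{v\}$, so $p<\Delta|C|$, and put $\Lambda_j=\Lambda\setminus\{v,v_1,\dots,v_{j-1}\}$.
Then
\begin{equation}\label{eq:recursion}
\xi(\Lambda,v)=1+\sum_C\omega(C)\prod_{j=1}^p\xi(\Lambda_j,v_j)^{-1}.
\end{equation}
By induction each factor of the product lies in $(0,2]$.
So the sum has absolute value at most $\sum_s(2^\Delta\Delta^2\theta)^s\leq1/2$, as required.

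\emph{Convergence of the ratios.}
We show by induction on $n$ that if $\Lambda$ and $\Lambda'$ agree on the ball of radius $n$ about $v$, then $|\xi(\Lambda,v)-\xi(\Lambda',v)|\leq2^{-n}$.
This is clear if $n=0$ or $v\notin\Lambda$.
Otherwise compare the two sums \eqref{eq:recursion}.
A set $C$ of size $s\leq n$ occurs in both or in neither, and $\Lambda_j,\Lambda'_j$ agree on the ball of radius $n-s$ about $v_j$.
Corresponding factors then differ by at most $4\cdot2^{s-n}$, so the two terms differ by at most $2\Delta s\,2^{\Delta s}2^{s-n}\theta^s$.
The same bound holds for $s>n$, because each term is at most $2^{\Delta s}\theta^s$ in absolute value.
Summing over $C$ and using \eqref{eq:theta} completes the induction.

For a finite set $W$, the ratio $\Xi(\Lambda\setminus W)/\Xi(\Lambda)$ is a product of $|W|$ factors of the form $\xi^{-1}$.
It is therefore at most $2^{|W|}$, and as $\Lambda$ exhausts $V$ it has a limit independent of the exhaustion.

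\emph{Convergence of the measures.}
Let $g$ be supported on a finite set $W$.
Expanding as before,
$$\int g\,d\mu_\Lambda=\sum_C\Big(\int g\prod_{v\in C}u_v\,d\mu\Big)\frac{\Xi(\Lambda\setminus N[W\cup C])}{\Xi(\Lambda)},$$
where now $C$ ranges over the subsets of $\Lambda$ all of whose components meet $N[W]$.
The term of $C$ is bounded by $K_g2^{\Delta|W|}(2^\Delta\theta)^{|C|}$.
The sum of $(2^\Delta\theta)^{|C|}$ over all such finite $C\subset V$ is at most $\big(1+\sum_s(2^\Delta\Delta^2\theta)^s\big)^{|N[W]|}$.
Dominated convergence finishes the proof, since local functions are dense in the continuous functions.
\end{proof}
\end{lemma}

\section{Building Subgroups at All Densities}\label{s:build}

We return to the setting of Section \ref{ss:labellings}, and let $G=\langle S\mid R\rangle\sim\Gm$.
Expectation over $R$ is written $\mathbb E$, and averages over labellings are written as integrals.

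Let $T$ be given by Theorem \ref{t:local} for $\delta=4k/(1-2d)$.
For a face $f$ of $Z$ let $U_f$ be the set of edges lying on paths of length at most $T$ that start at a vertex of $f$.
It contains the sides of $f$.
Let $V$ be the graph whose vertices are the faces of $Z$, with $f \neq f'$ adjacent when $U_f\cap U_{f'}\neq\emptyset$.
Distances and connectedness for sets of faces always refer to $V$.
By cocompactness there is $\Delta\geq2$ with $|N[f]|\leq\Delta$ for all $f$.
Take $\theta$ as in \eqref{eq:theta}, and put
\begin{equation}\label{eq:constants}
\sigma=11\Delta,\qquad \epsilon=(\theta/10)^{\sigma\Delta^{2\sigma}}.
\end{equation}
None of these constants depends on $l$.

\begin{definition}(Good labellings)\label{d:good}
Given $R$, let $B_f$ be the set of labellings $x$ such that $|x(\gamma)|_R<tL/3$ for some straight path $\gamma$ of length $t\leq T$ starting at a vertex of $f$.
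A labelling $x$ is \emph{good} if, for every face $f$, the word $x_f$ is a member of $R$ and $x\notin B_f$.
\end{definition}

The good labellings form a subshift of finite type over $F$, whose alphabet is the set of labellings of representatives for the $F$-orbits of edges.
Most of this section is spent on the following statement.

\begin{theorem}(Invariant good labellings)\label{t:measure}
With overwhelming probability, the set of good labellings carries an $F$-invariant Borel probability measure.
\end{theorem}

\subsection{The Distribution of the Relators}

Define a function on $A$ by
$$\rho(w)=\frac{N_l}{M}\,\#\{j:r_j=w\}.$$
For $J\subset\{1,\dots,k\}$ let $E_J$ be the operator that averages a function on $A$ over the coordinates outside $J$.
The next lemma says that any ten sides of a face can be completed to a relator in nearly the same number of ways.
Put $\eta=3^k/l$, which we may assume is at most $1$.

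\begin{lemma}(Ten sides are equidistributed)\label{l:psi}
With overwhelming probability there is a function $\psi$ on $A$ such that $|\rho-1-\psi|\leq\eta$ everywhere and $E_J\psi=0$ whenever $|J|\leq10$.

\begin{proof}
Let $|J|\leq10$.
Each value of $E_J\rho$ has the form $X/\mathbb EX$, where $X$ counts the relators that lie in $A$ and have given coordinates in $J$.
This is a binomial variable with
$$\mathbb EX=\frac M{N_l}\prod_{i\notin J}|A_i|\geq c\,b^{(d-10/k)l}$$
for a constant $c>0$.
By the Chernoff bound, $|X/\mathbb EX-1|>1/l$ has probability at most $2\exp(-\mathbb EX/3l^2)$.
As $d>10/k$ and there are at most $2^kb^l$ such variables, with overwhelming probability $|E_J\rho-1|\leq1/l$ for all $|J|\leq10$.

We now use Hoeffding's decomposition.
The functions $\rho_I=\sum_{J\subset I}(-1)^{|I\setminus J|}E_J\rho$ have sum $\rho$, and $E_J\rho_I=0$ unless $I\subset J$.
Put $\psi=\sum_{|I|>10}\rho_I$.
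Then $E_J\psi=0$ for $|J|\leq10$, and
$$\rho-1-\psi=\sum_{|I|\leq10}\ \sum_{J\subset I}(-1)^{|I\setminus J|}(E_J\rho-1)$$
is a sum of at most $3^k$ terms of size at most $1/l$.
\end{proof}
\end{lemma}

Write $\rho_f(x)=\rho(x_f)$ and $\psi_f(x)=\psi(x_f)$.
Weighting a labelling by finitely many of the $\rho_f$ amounts to inserting the words $x_f$ into $R$ and leaving the other relators independent.
This brings us to the situation of Section \ref{s:lengths}.

\begin{lemma}(Planting relators)\label{l:plant}
Fix a face $f_0$ and a finite set $\cE$ of faces.
As $l\to\infty$,
$$\mathbb E\int\prod_{f\in\cE}\rho_f\,d\mu\leq1+o(1),\qquad
\mathbb E\Big[\one_{\{R\text{ isoperimetric}\}}\int_{B_{f_0}}\prod_{f\in\cE}\rho_f\,d\mu\Big]=o(1).$$

\begin{proof}
Put $n=|\cE|$, and take $x\sim\mu$ independent of $R$.
For $\iota:\cE\to\{1,\dots,M\}$ let $\Omega_\iota$ be the event that $r_{\iota(f)}=x_f$ for all $f\in\cE$.
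Then
$$\prod_{f\in\cE}\rho_f=(N_l/M)^n\sum_\iota\one_{\Omega_\iota}.$$

First consider the maps $\iota$ whose fibres form a given partition of $\cE$ into $n-p$ classes, with $p\geq1$.
There are at most $M^{n-p}$ of them.
For each, $\Omega_\iota$ has probability $N_l^{p-n}\mu(\Sigma)$, where $\Sigma$ is the event that faces in the same class have the same label.
Let $n'\leq2p$ be the number of faces lying in classes of size at least two.
They form $n'-p$ classes, and by Theorem \ref{t:sparse} they have at least $(k-5)n'$ edges.
The event $\Sigma$ divides these edges into at most $k(n'-p)$ sets and asks the label to be constant on each set.
This prescribes at least $kp-5n'\geq(k-10)p$ labels in terms of the others, so $\mu(\Sigma)\leq b^{-(L-4)(k-10)p}$.
The contribution of the partition to either expectation is thus at most
$$\big(N_lM^{-1}b^{-(L-4)(k-10)}\big)^p=O\big(b^{-(d-10/k)lp}\big)=o(1).$$

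Now let $\iota$ be one of the at most $M^n$ injective maps.
Given any $x$, the event $\Omega_\iota$ has probability $N_l^{-n}$, and the first estimate follows.
Conditioned on $\Omega_\iota$, the labelling $x$ still has law $\mu$, and $R$ consists of $P=(x_f)_{f\in\cE}$ together with $M-n$ uniformly random words, independent of each other and of $x$.
Let $\gamma$ be one of the finitely many paths in the definition of $B_{f_0}$, of length $t$.
If $|x(\gamma)|_R<tL/3$, then either $|x(\gamma)|_P<tL/3$ or $|x(\gamma)|_R<|x(\gamma)|_P$.
The first event has probability $o(1)$ by Lemma \ref{l:few}.
The probability that the second occurs with $R$ isoperimetric is $o(1)$, by Theorem \ref{t:shortcuts} applied for each fixed $x$.
These bounds do not depend on $\iota$, and the second estimate follows.
\end{proof}
\end{lemma}

\begin{corollary}(Local smallness)\label{c:small}
Put $\zeta_f=\max\{\eta,\one_{B_f}\}$.
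With overwhelming probability,
$$\int\zeta_{f_0}\prod_{f\in\cE}|\psi_f|\,d\mu\leq\epsilon$$
for all $f_0$ and $\cE$ such that $\cE\cup\{f_0\}$ is connected and has at most $\sigma$ elements.

\begin{proof}
When Lemma \ref{l:psi} holds, the integrand is at most $(\eta+\one_{B_{f_0}})\prod_{f\in\cE}(2+\rho_f)$.
Expand the product.
By Lemma \ref{l:plant}, Theorem \ref{t:GO} and Markov's inequality, its integral tends to $0$ in probability.
The integral depends only on the $F$-orbit of $(f_0,\cE)$, and there are finitely many such orbits.
\end{proof}
\end{corollary}

\subsection{An Invariant Measure on Good Labellings}

The functions $\psi_f$ are not small.
What makes the cluster expansion converge is that, by sparsity, a product of them integrates to zero unless a definite proportion of the faces also carry a small factor.

\begin{proof}[Proof of Theorem \ref{t:measure}]
Fix $R$ satisfying the conclusions of Lemma \ref{l:psi} and Corollary \ref{c:small}.
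Put
$$u_f=\rho_f\,(1-\one_{B_f})-1,\qquad\beta_f=u_f-\psi_f .$$
These functions are supported on $\{f\}$, and $u_f\geq-1$.
We have $\psi\geq\rho-2\geq-2$.
On $B_f$ we have $\beta_f=-1-\psi_f$, and elsewhere $|\beta_f|\leq\eta$.
Therefore
\begin{equation}\label{eq:dominate}
|\psi_f|\leq4+\psi_f,\qquad|\beta_f|\leq(4+\psi_f)\,\zeta_f .
\end{equation}

\begin{claim}\label{cl:vanish}
Let $\cJ\subset\cC$ and $W$ be finite sets of faces, and let $\phi$ be supported on $\cJ\cup W$.
If $\int\phi\prod_{f\in\cC\setminus\cJ}\psi_f\,d\mu\neq0$, then $|\cC|\leq\sigma(|\cJ|+|W|)$.
\begin{proof}
Otherwise $|\cC|/11>|N[\cJ\cup W]|$.
By Corollary \ref{c:loose}, some $f\in\cC\setminus N[\cJ\cup W]$ shares at most $10$ sides with the other faces of $\cC$.
The labels of its remaining sides appear only in the factor $\psi_f$.
Integrating over these labels first gives zero, by Lemma \ref{l:psi}.
\end{proof}
\end{claim}

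\begin{claim}\label{cl:separated}
Let $\cE$ and $\cJ'$ be finite sets of faces, with distinct elements of $\cJ'$ at distance more than $2\sigma$.
Then
$$\Big|\int\prod_{f\in\cJ'}\zeta_f\prod_{f\in\cE}\psi_f\,d\mu\Big|\leq\epsilon^{|\cJ'|}.$$
\begin{proof}
The integral is a product of integrals over the components $\cC$ of $\cE\cup\cJ'$, and we may assume that none of these vanishes.
By Claim \ref{cl:vanish}, each component satisfies $|\cC|\leq\sigma|\cC\cap\cJ'|$, and in particular meets $\cJ'$.
Suppose that it contains two or more elements of $\cJ'$.
The balls of radius $\sigma$ about them are disjoint, and by connectedness each contains at least $\sigma+1$ elements of $\cC$.
This is a contradiction.
So there are exactly $|\cJ'|$ components, each with one element of $\cJ'$ and at most $\sigma$ elements in all.
Apply Corollary \ref{c:small} to each.
\end{proof}
\end{claim}

We now verify \eqref{eq:hyp}.
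Let $g$ be supported on a finite set $W$, and let $\cF$ be a finite set of faces.
Then
$$\int g\prod_{f\in\cF}u_f\,d\mu=\sum_{\cJ\subset\cF}\int g\prod_{f\in\cJ}\beta_f\prod_{f\in\cF\setminus\cJ}\psi_f\,d\mu .$$
By Claim \ref{cl:vanish}, a non-zero term has $|\cJ|\geq|\cF|/\sigma-|W|$.
For such a term choose a maximal subset $\cJ'\subset\cJ$ with pairwise distances more than $2\sigma$, so that $|\cJ'|\geq|\cJ|\Delta^{-2\sigma}$.
By \eqref{eq:dominate}, the inequality $\zeta_f\leq1$ and Claim \ref{cl:separated}, the absolute value of the term is at most
\begin{align*}
\|g\|_\infty\int\prod_{f\in\cJ'}\zeta_f\prod_{f\in\cF}(4+\psi_f)\,d\mu
&=\|g\|_\infty\sum_{\cE\subset\cF}4^{|\cF\setminus\cE|}\int\prod_{f\in\cJ'}\zeta_f\prod_{f\in\cE}\psi_f\,d\mu\\
&\leq\|g\|_\infty\,5^{|\cF|}\epsilon^{|\cJ'|}.
\end{align*}
By \eqref{eq:constants}, $\epsilon^{|\cJ'|}\leq\epsilon^{-|W|}(\theta/10)^{|\cF|}$.
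There are $2^{|\cF|}$ terms, so
$$\Big|\int g\prod_{f\in\cF}u_f\,d\mu\Big|\leq\|g\|_\infty\,\epsilon^{-|W|}\,\theta^{|\cF|}.$$
For $g=1$ we may take $W=\emptyset$, and so \eqref{eq:hyp} holds with $K_1=1$.

Let $\mu_\infty$ be the limit measure given by Lemma \ref{l:cluster}.
An element $h\in F$ carries $\mu_\Lambda$ to $\mu_{h\Lambda}$, and carries exhaustions to exhaustions.
Hence $\mu_\infty$ is $F$-invariant.
For each face $f$, the set $\{u_f=-1\}$ is open and closed, and it has $\mu_\Lambda$-measure zero once $f\in\Lambda$.
So $\mu_\infty$-almost every labelling has $u_f>-1$ for all $f$, which says exactly that it is good.
\end{proof}

\subsection{Quasi-convex Subgroups}

It remains to make the labelling periodic and to pass from short geodesics to long ones.

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that the conclusions of Theorems \ref{t:GO} and \ref{t:measure} hold.
By Theorem \ref{t:bowen} there is a good labelling $x$ fixed by a finite index subgroup $F'\leq F$.
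Let $Y'$ be a component of $F'\backslash Z$.
It is a finite cover of $Y$ whose edges are labelled by words, and each of its faces reads a relator.
Reading labels along paths from a base vertex defines a homomorphism $\varphi:\pi_1Y'\to G$ and a $\varphi$-equivariant map $\Phi:\widetilde Y^{(0)}\to G$.

Divide the metric of the Cayley graph of $G$ by $L$.
It becomes $\delta$-hyperbolic for $\delta=4k/(1-2d)$, and $\Phi$ becomes $2$-Lipschitz.
Let $v_0,\dots,v_n$ be the vertices of a geodesic in $\widetilde Y^{(1)}$.
The covering $\widetilde Y\to Y'$ factors through $Z$, and there each subpath of the geodesic becomes a straight path starting at a vertex of some face.
As $x$ is good,
$$\operatorname{dist}(\Phi(v_i),\Phi(v_j))\geq|i-j|/3\quad\text{whenever }|i-j|\leq T .$$
Theorem \ref{t:local} gives $\operatorname{dist}(\Phi(v_0),\Phi(v_n))\geq n/\lambda-\lambda$.

So $\Phi$ is a quasi-isometric embedding.
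Since $\pi_1Y'$ acts properly and cocompactly on $\widetilde Y^{(1)}$, the same is true of $\varphi$.
The kernel of $\varphi$ is therefore finite, and it is trivial because $\pi_1Y$ is torsion-free.
The image is undistorted in the hyperbolic group $G$, and hence quasi-convex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:fixed}]
Apply Theorem \ref{t:main} to the complexes of Lemma \ref{l:examples}.
In case (2), truncate the octahedron along the polar planes of its vertices.
This gives a compact hyperbolic reflection orbifold with totally geodesic boundary and fundamental group $\Gamma$.
A torsion-free finite index subgroup corresponds to a finite manifold cover.
\end{proof}

\subsection{Incoherence and the Membership Problem}

We finish by applying Theorem \ref{t:main} to one well chosen complex.

\begin{proof}[Proof of Theorem \ref{t:headline}]
By Higman \cite{Higman}, some finitely presented group contains every finitely generated recursively presented group.
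By Bridson \cite{Bridson}, it embeds in a finitely presented group $U$ with no proper subgroup of finite index.
Fix $k>10/d$.
Lemma \ref{l:rips} gives a directed $k$-gonal complex $Y$ and a surjection $\pi_1Y\to U$ with finitely generated kernel $N_0$.

By Theorem \ref{t:main}, with overwhelming probability a finite index subgroup $K\leq\pi_1Y$ embeds in $G$, and we identify $K$ with its image.
The image of $K$ in $U$ has finite index, so it is all of $U$.
The kernel $N=K\cap N_0$ has finite index in $N_0$, so it is finitely generated.
Any finitely generated recursively presented group is a subgroup of $U=K/N$.
Its preimage $P\leq K$ is finitely generated, and this proves the main assertion.

(1) Take $P/N\cong\mathbb Z\wr\mathbb Z$.
If $P$ were finitely presented then so would be $P/N$, because $N$ is finitely generated.
But $\mathbb Z\wr\mathbb Z$ is not finitely presented.

(2) Take $P/N$ with unsolvable word problem.
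An algorithm for membership in $N$ would solve it.

(3) The subgroup $N$ is not separable in $K$, since $K/N$ is non-trivial and has no proper finite index subgroup.
Hence it is not separable in $G$.
Finally, $U$ contains $F_2\times\mathbb Z$.
In this group $F_2\times\{0\}$ and the graph of a surjection $F_2\to\mathbb Z$ are finitely generated, and their intersection is not.
The same is then true of their preimages in $K$.
\end{proof}

\begin{thebibliography}{FLSP26}

\bibitem[Ago13]{Agol}
Ian Agol.
\newblock The virtual Haken conjecture. With an appendix by I.~Agol, D.~Groves and J.~Manning.
\newblock {\em Doc. Math.}, 18:1045--1087, 2013.

\bibitem[BH99]{BH}
Martin~R. Bridson and Andr\'e Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Springer-Verlag, Berlin, 1999.

\bibitem[Bou97]{Bourdon}
Marc Bourdon.
\newblock Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow.
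\newblock {\em Geom. Funct. Anal.}, 7(2):245--268, 1997.

\bibitem[Bow09]{Bowen}
Lewis Bowen.
\newblock Free groups in lattices.
\newblock {\em Geom. Topol.}, 13(5):3021--3054, 2009.

\bibitem[Bri98]{Bridson}
Martin~R. Bridson.
\newblock Controlled embeddings into groups that have no non-trivial finite quotients.
\newblock {\em Geom. Topol. Monogr.}, 1:99--116, 1998.

\bibitem[CDP90]{CDP}
Michel Coornaert, Thomas Delzant, and Athanase Papadopoulos.
\newblock {\em G\'eom\'etrie et th\'eorie des groupes}, volume 1441 of {\em Lecture Notes in Mathematics}.
\newblock Springer-Verlag, Berlin, 1990.

\bibitem[CW14]{CWilton}
Danny Calegari and Henry Wilton.
\newblock 3-manifolds everywhere.
\newblock {\em arXiv:1404.7043}, 2014.

\bibitem[CW15]{CWalker}
Danny Calegari and Alden Walker.
\newblock Random groups contain surface subgroups.
\newblock {\em J. Amer. Math. Soc.}, 28(2):383--419, 2015.

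\bibitem[Dob96]{Dobrushin}
R.~L. Dobrushin.
\newblock Estimates of semi-invariants for the Ising model at low temperatures.
\newblock {\em Amer. Math. Soc. Transl. Ser. 2}, 177:59--81, 1996.

\bibitem[FLSP26]{FLS}
Sam~P. Fisher, Marco Linton, and Pablo S\'anchez-Peralta.
\newblock Coherent RFRS groups.
\newblock {\em arXiv:2603.16763}, 2026.

\bibitem[Fro22]{Frost}
Jordan Frost.
\newblock Round trees and conformal dimension in random groups: low density to high density.
\newblock {\em arXiv:2204.05165}, 2022.

\bibitem[Gro93]{Gromov}
M.~Gromov.
\newblock Asymptotic invariants of infinite groups.
\newblock In {\em Geometric group theory, Vol.~2}, volume 182 of {\em London Math. Soc. Lecture Note Ser.} Cambridge Univ. Press, 1993.

\bibitem[Hig61]{Higman}
Graham Higman.
\newblock Subgroups of finitely presented groups.
\newblock {\em Proc. Roy. Soc. London Ser. A}, 262:455--475, 1961.

\bibitem[HW08]{HW}
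Fr\'ed\'eric Haglund and Daniel~T. Wise.
\newblock Special cube complexes.
\newblock {\em Geom. Funct. Anal.}, 17(5):1551--1620, 2008.

\bibitem[KK13]{KK}
Marcin Kotowski and Micha{\l} Kotowski.
\newblock Random groups and property (T): \.{Z}uk's theorem revisited.
\newblock {\em J. Lond. Math. Soc. (2)}, 88(2):396--416, 2013.

\bibitem[KKW22]{KKW}
Dawid Kielak, Robert Kropholler, and Gareth Wilkes.
\newblock $\ell^2$-Betti numbers and coherence of random groups.
\newblock {\em J. Lond. Math. Soc. (2)}, 106, 2022. arXiv:2003.06354.

\bibitem[KP86]{KP}
R.~Koteck\'y and D.~Preiss.
\newblock Cluster expansion for abstract polymer models.
\newblock {\em Comm. Math. Phys.}, 103(3):491--498, 1986.

\bibitem[MW02]{MW}
Jonathan~P. McCammond and Daniel~T. Wise.
\newblock Fans and ladders in small cancellation theory.
\newblock {\em Proc. London Math. Soc. (3)}, 84(3):599--644, 2002.

\bibitem[Oll05]{Ollivier}
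Yann Ollivier.
\newblock {\em A January 2005 invitation to random groups}, volume~10 of {\em Ensaios Matem\'aticos}.
\newblock Sociedade Brasileira de Matem\'atica, 2005.

\bibitem[Opp26]{Oppenheim}
Izhar Oppenheim.
\newblock The property (T) threshold for random groups and Banach fixed point properties.
\newblock {\em arXiv:2609.21255}, 2026.

\bibitem[OW11]{OW}
Yann Ollivier and Daniel~T. Wise.
\newblock Cubulating random groups at density less than $1/6$.
\newblock {\em Trans. Amer. Math. Soc.}, 363(9):4701--4733, 2011.

\bibitem[Rip82]{Rips}
E.~Rips.
\newblock Subgroups of small cancellation groups.
\newblock {\em Bull. London Math. Soc.}, 14(1):45--47, 1982.

\bibitem[Riv10]{Rivin}
Igor Rivin.
\newblock Growth in free groups (and other stories)---twelve years later.
\newblock {\em Illinois J. Math.}, 54(1):327--370, 2010.

\bibitem[SS05]{SS}
Alexander~D. Scott and Alan~D. Sokal.
\newblock The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma.
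\newblock {\em J. Stat. Phys.}, 118:1151--1261, 2005.

\bibitem[Wis98]{Wise-incoherent}
Daniel~T. Wise.
\newblock Incoherent negatively curved groups.
\newblock {\em Proc. Amer. Math. Soc.}, 126(4):957--964, 1998.

\bibitem[Wis20]{Wise-survey}
Daniel~T. Wise.
\newblock An invitation to coherent groups.
\newblock In {\em What's next? The mathematical legacy of William P. Thurston}, volume 205 of {\em Ann. of Math. Stud.} Princeton Univ. Press, 2020.

\bibitem[\.{Z}uk03]{Zuk}
A.~\.{Z}uk.
\newblock Property (T) and Kazhdan constants for discrete groups.
\newblock {\em Geom. Funct. Anal.}, 13(3):643--670, 2003.

\end{thebibliography}

\end{document}
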